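\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\De}{\Delta}
\newcommand{\pd}{\partial}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[Eigenfunctions with few critical points]{High energy eigenfunctions with few critical points\\ on round spheres and on manifolds\\ without symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Yau's question of whether the number of critical points of a Laplace eigenfunction must grow with the eigenvalue. Jakobson and Nadirashvili found a counterexample on the two-torus, but Gu and Yau have recently shown that the answer is affirmative for every metric on every other closed orientable surface. Our main result is that the answer is negative for the round sphere of each dimension $d\geq3$. Every eigenspace contains a Morse function with at most $2d+10$ critical points, and infinitely many contain one with exactly six. We also show that this phenomenon does not require any symmetry: in each dimension $d\geq3$ there is a closed Riemannian manifold with trivial isometry group carrying eigenfunctions of arbitrarily high energy with exactly four critical points. As an application, we obtain Dirichlet eigenfunctions with seven interior critical points on Euclidean balls of dimension at least four. The proofs exploit multiple eigenvalues, as in the theory of inverse localization.
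\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the set of critical points of high energy eigenfunctions on a closed connected Riemannian manifold $(M,g)$ of dimension~$d$. By an eigenfunction we mean a nonzero real solution of
\begin{equation*}
\De_g u+\la u=0\,.
\end{equation*}
Such a function changes sign in every ball of radius $C\la^{-1/2}$, so one expects it to have many critical points when $\la$ is large. Yau~\cite{Yau} asked whether their number must indeed grow with the eigenvalue.

It is well understood that there can be a lot of them. For $d\geq3$, the first nontrivial eigenfunction has as many critical points as one wishes if the metric is suitably chosen~\cite{EP}, and there are smooth metrics on the two-torus whose eigenfunctions can have infinitely many isolated ones~\cite{BLS}. On the round sphere~$\SS^d$, Kozhasov~\cite{Koz} constructed spherical harmonics of degree~$n$ with the largest finite number of critical points allowed by algebraic geometry, which is of order~$n^d$.

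Yau's question concerns the opposite direction. Jakobson and Nadirashvili~\cite{JN} found a metric on the two-torus with a sequence of eigenfunctions whose eigenvalues tend to infinity and whose number of critical points stays bounded. Very recently, Gu and Yau~\cite{GY} proved that the torus is exceptional: for any smooth metric on any other closed orientable surface, the number of critical points tends to infinity with the eigenvalue. This applies, in particular, to the spherical harmonics on~$\SS^2$. Their paper also records the question of whether a metric with a sequence as in~\cite{JN} must have a global symmetry.

Much less is known in higher dimensions. There are three-manifolds with sequences of eigenfunctions that have only two nodal domains~\cite{JZ}, but this does not bound the number of critical points. Pulling back the example of~\cite{JN} to a product does not help either, since the critical points cease to be isolated. We are not aware of any previous counterexample to Yau's question, in any dimension, that is simply connected or has trivial isometry group.

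Our aim is to settle the question for round spheres, and to show that no symmetry is needed, in all dimensions $d\geq3$. Recall that the eigenfunctions of the round sphere $\SS^d\subset\RR^{d+1}$ are the spherical harmonics, those of degree~$n$ having eigenvalue $n(n+d-1)$. The main result is the following:

\begin{theorem}\label{T1}
Let $d\geq3$ and $n\geq3$. There is a spherical harmonic of degree~$n$ on~$\SS^d$ which is a Morse function and whose number of critical points is:
\begin{enumerate}
\item six or ten if $n$ is odd, and exactly six if $n$ is a prime larger than~$d$;
\item $2d+10$ if $n$ is even.
\end{enumerate}
\end{theorem}

Together with~\cite{GY} and the trivial case $d=1$, this shows that the least number of critical points of a spherical harmonic of degree~$n$ on~$\SS^d$ tends to infinity with~$n$ if $d\leq2$, and is bounded in~$n$ if $d\geq3$. There is a similar statement for Euclidean balls, which we postpone to Theorem~\ref{T.ball}.

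\begin{remark}
The dependence on~$d$ in part~(2) cannot be avoided. An even function descends to $\RR P^d$, so by the Lusternik--Schnirelmann theorem it has at least $2d+2$ critical points on~$\SS^d$. We do not know whether the number six in part~(1) is optimal.
\end{remark}

Let us put the construction in context. Enciso, Garc\'\i a-Ruiz and Peralta-Salas~\cite{EGP} prove inverse localization theorems for the harmonic oscillator and Coulomb operators on hyperbolic spaces. They add separated eigenfunctions with different angular momenta and the same eigenvalue, in such a way that the sum reproduces a prescribed model near a point. The curvature is kept as a free parameter, and is fixed at the end so that the required modes exist. Our construction has analogs of both features. The difference is that we use the multiplicity to remove critical points, so we must also control the eigenfunction away from the region where it follows the model.

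Specifically, let $z,\zeta$ be two complex coordinates on~$\RR^{d+1}$ and $k:=n-1$. The function $\Real(\zeta^k z)$ attains its extrema on just two closed curves, which wind many times around the sphere. The use of such long crests goes back to~\cite{JN}. The obstacle on a sphere is the set $\{\zeta=0\}$, where this function vanishes to order~$k$. For odd~$n$ we add $\ep$ times a harmonic of the same degree with angular momentum one in the $\zeta$-plane. In the variable $\xi:=\ep^{-1/(k-1)}\zeta$, a multiple of the sum converges, as $\ep\to0$, to the model
\begin{equation*}
\Real(\xi^k z+\xi)\,.
\end{equation*}
For fixed $z\neq0$ this has $k-1$ saddles, which is what one sees on a surface. However, as $z$ goes around a circle the saddles are cyclically permuted. They therefore lie on a single closed curve, and along this curve the model has only two critical points. Resolving a degenerate spherical harmonic by adding a small multiple of another one is a classical device, used for instance by Lewy~\cite{Lewy} to minimize the number of nodal domains.

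Our second result answers the question about symmetries in the negative in all dimensions $d\geq3$:

\begin{theorem}\label{T2}
The following statements hold.
\begin{enumerate}
\item For every $d\geq3$ there is a smooth metric on $\SS^1\times\SS^{d-1}$ with trivial isometry group which has a sequence of eigenfunctions, with eigenvalues tending to infinity, that are Morse functions with exactly four critical points.
\item For every $d\geq5$ there are smooth metrics on~$\SS^d$ with trivial isometry group, arbitrarily close to the round one in the $C^\infty$ topology, for which the functions constructed in Theorem~\ref{T1}(1) are still eigenfunctions, with the same eigenvalues.
\end{enumerate}
\end{theorem}

In part~(1) there is no symmetry to produce multiple eigenvalues. This is where we keep a parameter free: it is a warping function, which we adjust so that infinitely many eigenvalues become multiple.

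\begin{remark}
By the Morse inequalities, four is the least number of critical points of a Morse function on $\SS^1\times\SS^{d-1}$. We do not know whether part~(2) holds for $d=3,4$. Our results say nothing about generic metrics.
\end{remark}

\section{Separated eigenfunctions on round spheres}\label{S.sep}

We write the points of $\SS^d\subset\RR^{d+1}$ as $(z,\zeta,t)\in\CC\times\CC\times\RR^{d-3}$, with
\begin{equation*}
z=x_1+ix_2\,,\qquad \zeta=x_3+ix_4=re^{i\theta}\,,
\end{equation*}
and denote by $\De$ the round Laplacian. We fix $n\geq3$ and set $k:=n-1$. The polynomial $\zeta^kz$ is holomorphic, so $\Real(\zeta^kz)$ is a spherical harmonic of degree~$n$.

On functions that depend only on~$\zeta$, the Laplacian acts as
\begin{equation*}
\De=(1-r^2)\,\pd_r^2+\Big(\frac1r-d\,r\Big)\pd_r+\frac1{r^2}\,\pd_\theta^2\,.
\end{equation*}
Let $F$ denote the Gauss hypergeometric function. For $0\leq l\leq n$ with $n-l$ even, consider the polynomial
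\begin{equation*}
b_l(r):=r^l\,F\Big(-\frac{n-l}2,\frac{n+l+d-1}2;l+1;r^2\Big)\,.
\end{equation*}
The hypergeometric equation shows that $b_l(r)\cos l\theta$ is a spherical harmonic of degree~$n$. As $b_l$ solves a second order ODE which is regular on $(0,1)$, its zeros in this interval are simple.

We will also use the function
\begin{equation*}
a(r):=r^k\sqrt{1-r^2}\,,\qquad a'(r)=\frac{r^{k-1}(k-nr^2)}{\sqrt{1-r^2}}\,.
\end{equation*}
Its only critical point in $(0,1)$ is $r_*:=\sqrt{1-1/n}$. Moreover, $a''(r_*)<0$ and $a'(r)\to-\infty$ as $r\to1$.

\begin{lemma}\label{L.zeros}
If $n$ is a prime larger than~$d$, then $b_1(r_*)\neq0$. If $n$ is even, then $b_0'$ and $b_2$ have no common zeros in $(0,1)$.
\end{lemma}

\begin{proof}
The first assertion is proved in Appendix~A. For the second, put $\alpha:=1-\frac n2$, $\beta:=\frac{n+d+1}2$ and $G(y):=F(\alpha,\beta;2;y)$. Then $b_0'(r)$ is a nonzero multiple of $rG(r^2)$, and $b_2(r)=r^2F(\alpha,\beta;3;r^2)$. By~\cite[15.5.6]{DLMF},
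\begin{equation*}
\frac{d}{dy}\Big[(1-y)^{\alpha+\beta-2}G(y)\Big]=\frac{(2-\alpha)(2-\beta)}2\,(1-y)^{\alpha+\beta-3}F(\alpha,\beta;3;y)\,.
\end{equation*}
A common zero would thus give a double zero of~$G$ in $(0,1)$. This is impossible, because $G$ is a nontrivial solution of a hypergeometric equation.
\end{proof}

All our counts of critical points rest on the next observation.

\begin{lemma}\label{L.red}
Let $X$ be a manifold, let $\Psi:X\to\CC\setminus\{0\}$ and $B:X\to\RR$ be smooth, and let $m\geq1$. Consider on $X\times\SS^m$ the function
\begin{equation*}
u(x,\om):=\Real\big[\Psi(x)(\om_1+i\om_2)\big]+B(x)\,.
\end{equation*}
Its critical points are the points $(x,\om)$ such that, for one choice of the sign, $\om_1+i\om_2=\pm\overline{\Psi(x)}/|\Psi(x)|$ and $x$ is a critical point of
\begin{equation*}
U_\pm:=B\pm|\Psi|\,.
\end{equation*}
At such a point $u=U_\pm$, and the Hessian of~$u$ is equivalent to the direct sum of the Hessian of~$U_\pm$ and a definite form of rank~$m$, which is negative for~$U_+$ and positive for~$U_-$.
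\end{lemma}

\begin{proof}
Multiplying $\om_1+i\om_2$ by $\Psi(x)/|\Psi(x)|$ defines a diffeomorphism of $X\times\SS^m$. In the new variables $u=|\Psi(x)|\,\om_1+B(x)$. The function~$\om_1$ has two critical points on~$\SS^m$, a nondegenerate maximum and a nondegenerate minimum. At both of them the mixed second derivatives of~$u$ vanish, and the lemma follows.
\end{proof}

We will apply this to functions on~$\SS^d$ of the form
\begin{equation}\label{form}
u=\Real(\zeta^kz)+B(\zeta)\,,
\end{equation}
where $B$ is a real polynomial in $x_3,x_4$. They have no critical points on the circle $\{r=1\}$, because there the vector $(\overline\zeta{}^{\,k},0,0)$ is tangent to the sphere and the derivative of~$u$ along it equals~$1$. On the region $\{0<r<1\}$ we write $(z,t)=\sqrt{1-r^2}\,\om$ with $\om\in\SS^{d-2}$. Then Lemma~\ref{L.red} applies, with $X$ the punctured unit disk, $m=d-2$ and
\begin{equation}\label{Upm}
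U_\pm=B\pm a(r)\,.
\end{equation}
The remaining set $\Sigma:=\{\zeta=0\}\cong\SS^{d-2}$ will be examined directly.

\section{Proof of Theorem~\ref{T1}}\label{S.T1}

\subsection{Odd degrees}

Let $n$ be odd and write $b:=b_1$, so that $b(r)=r+\cO(r^3)$. We claim that the spherical harmonic
\begin{equation}\label{uodd}
u:=\Real(\zeta^kz)+\ep\, b(r)\cos\theta
\end{equation}
has the desired properties for all small enough $\ep>0$.

Since $k\geq2$, on~$\Sigma$ we have $du=\ep\,dx_3\neq0$. Hence all the critical points come from those of the functions~\eqref{Upm}. As $U_-(r,\theta)=-U_+(r,\theta+\pi)$, it suffices to study
\begin{equation*}
U_+=a(r)+\ep\, b(r)\cos\theta\,.
\end{equation*}
Its critical points in the punctured disk are the solutions of
\begin{equation}\label{crit}
b(r)\sin\theta=0\,,\qquad a'(r)+\ep\, b'(r)\cos\theta=0\,.
\end{equation}

Near zero, $a'/b'$ is an analytic function of the form $kr^{k-1}(1+\cO(r^2))$. We can therefore fix $r_0\in(0,r_*)$ such that $b$, $b'$, $a'$ and $(a'/b')'$ are positive on $(0,r_0]$. We also fix a compact interval $I\subset(r_0,1)$, with $r_*$ in its interior, on which $a''<0$ and $b$ has no zeros except possibly~$r_*$. On $[r_0,1)\setminus I$ the function $|a'|$ is bounded from below by a positive constant, so for small~$\ep$ every solution of~\eqref{crit} has $r<r_0$ or $r\in I$.

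Suppose first that $r<r_0$. Then~\eqref{crit} is equivalent to $\theta=\pi$ and $a'/b'=\ep$, which has exactly one solution when $\ep$ is small. The Hessian of~$U_+$ in the coordinates $(r,\theta)$ is diagonal there, with entries
\begin{equation*}
a''-\ep b''=b'\,(a'/b')'>0\,,\qquad \ep b>0\,.
\end{equation*}
This point is thus a nondegenerate local minimum. The critical value is negative, since $a-\ep b$ vanishes at~$0$ and decreases up to this point.

Suppose now that $r\in I$. For each $\theta\in\{0,\pi\}$ and small~$\ep$, the second equation in~\eqref{crit} has exactly one solution in~$I$. The function~$b$ does not vanish at it. Indeed, this is clear if $b(r_*)\neq0$, and otherwise $b'(r_*)\neq0=a'(r_*)$, so the solution is not~$r_*$. The Hessian is again diagonal, with entries
\begin{equation*}
a''+\ep b''\cos\theta<0\,,\qquad -\ep b\cos\theta\neq0\,,
\end{equation*}
so we obtain two nondegenerate critical points. If $b(r_*)\neq0$, there are no others, and one of them is a maximum and the other a saddle. If $b(r_*)=0$, there are exactly two more, given by $r=r_*$ and $\cos\theta=0$. They are nondegenerate too, as the Hessian determinant there is $-\ep^2b'(r_*)^2$. In both cases the critical values with $r\in I$ are close to $a(r_*)>0$.

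Consequently, each of the functions $U_\pm$ has three critical points if $b(r_*)\neq0$ and five otherwise, all nondegenerate. By Lemma~\ref{L.red}, $u$ is a Morse function with six or ten critical points, respectively. Part~(1) now follows from Lemma~\ref{L.zeros}.

\begin{remark}\label{R.nodal}
The proof shows that $0$ is a regular value of~$u$. When there are six critical points, those where $u<0$ have indices $0$, $1$ and $d-2$, and those where $u>0$ have indices $2$, $d-1$ and~$d$. In particular, $u$ has a single local maximum and a single local minimum, and therefore two nodal domains. For $d=3$ the set $\{u\leq0\}$ consists of a ball and two $1$-handles, so the nodal set is a connected surface of genus two, however large the degree is.
\end{remark}

\subsection{Even degrees}

Let $n\geq4$ be even, so that $k\geq3$. We have $b_0(r)=1-cr^2+\cO(r^4)$ with $c:=n(n+d-1)/4$. For small $\ep>0$, let us start with the spherical harmonic
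\begin{equation*}
u_0:=\Real(\zeta^kz)+\ep\, b_0(r)\,.
\end{equation*}
Near~$\Sigma$ it equals $\ep(1-cr^2)+\cO(r^3)$, so $\Sigma$ is a critical manifold with negative definite normal Hessian.

The functions $U_\pm=\ep b_0\pm a$ are now radial. On a small interval $(0,r_0]$ we have $a'>0>b_0'$, and
\begin{equation*}
-\frac{a'}{b_0'}=\frac k{2c}\,r^{k-2}\big(1+\cO(r^2)\big)
\end{equation*}
has positive derivative. So, for small~$\ep$, on this interval $U_-'$ has no zeros and $U_+'$ has exactly one, say $r_1$, which is simple and tends to~$0$ with~$\ep$. On $[r_0,1)$, arguing as before, $U_\pm'$ has exactly one zero $r_\pm$, which is simple and tends to~$r_*$.

By Lemma~\ref{L.red}, $u_0$ is a Morse--Bott function. Its critical set consists of~$\Sigma$ and three circles, each parametrized bijectively by $\theta\in\RR/2\pi\mathbb Z$, on which $r$ equals $r_1$, $r_+$ and $r_-$, respectively.

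If $\ep$ is small, $b_2$ does not vanish at any of these three radii. For~$r_1$ this holds because $b_2(r)=r^2+\cO(r^4)$. For~$r_\pm$ it is clear when $b_2(r_*)\neq0$. When $b_2(r_*)=0$, Lemma~\ref{L.zeros} gives $b_0'(r_*)\neq0$, so $r_\pm\neq r_*$, and we use that the zeros of~$b_2$ are isolated. Let us fix such an~$\ep$.

Next, take a quadratic form $q(z,t)$ on~$\RR^{d-1}$ with distinct eigenvalues, whose restriction to~$\Sigma$ is a Morse function with $2(d-1)$ critical points. Set $P:=(|z|^2+|t|^2)^{n/2-1}q$. Then
\begin{equation*}
v_0:=\sum_{j=0}^{n/2}\frac{(-1)^jx_3^{2j}}{(2j)!}\,\De_{\RR^{d-1}}^jP
\end{equation*}
is a homogeneous harmonic polynomial of degree~$n$ that equals~$q$ on~$\Sigma$. For small $\eta>0$, the spherical harmonic
\begin{equation*}
v:=b_2(r)\cos2\theta+\eta\, v_0
\end{equation*}
restricts to a Morse function with four critical points on each of the three circles, and to $\eta q$ on~$\Sigma$.

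Finally, consider $u:=u_0+\delta v$ with $\delta>0$ small. Its critical points lie near the critical manifolds of~$u_0$. Near each of these we can solve the equations in the normal directions by the implicit function theorem. The resulting function on the critical manifold equals a constant plus $\delta(v+\cO(\delta))$ in the $C^2$ norm. Therefore $u$ is a Morse function with $3\cdot4+2(d-1)=2d+10$ critical points, which completes the proof of Theorem~\ref{T1}.

\section{The Dirichlet Laplacian on Euclidean balls}\label{S.ball}

The counterpart of Theorem~\ref{T1} for flat domains reads as follows:

\begin{theorem}\label{T.ball}
For every $D\geq4$, the unit ball of~$\RR^D$ has a sequence of Dirichlet eigenfunctions, with eigenvalues tending to infinity, that have exactly seven critical points in the open ball.
\end{theorem}

\begin{proof}
Let $n\geq D$ be a prime, and let $u$ be the spherical harmonic~\eqref{uodd} on~$\SS^{D-1}$, which has six critical points. Let $\mu$ be the first positive zero of the Bessel function $J_{n+D/2-1}$, and put $f(\rho):=\rho^{1-D/2}J_{n+D/2-1}(\mu\rho)$. In polar coordinates, $f(\rho)\,u(\om)$ is a Dirichlet eigenfunction with eigenvalue~$\mu^2$.

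The function $f$ is positive on $(0,1)$ and vanishes at both endpoints. The function $W:=\rho^{D-1}f'$ satisfies $W(0)=0$ and
\begin{equation*}
W'=\rho^{D-3}\big[n(n+D-2)-\mu^2\rho^2\big]f\,.
\end{equation*}
Thus $W'$ is positive near~$0$ and changes sign at most once in $(0,1)$. It follows that $f'$ has exactly one zero $\rho_*$ in $(0,1)$, and that $\mu^2>n(n+D-2)$.

The center of the ball is a critical point, because $n\geq2$. Any other interior critical point satisfies $du(\om)=0$ and $f'(\rho)\,u(\om)=0$. By Remark~\ref{R.nodal}, the first condition implies $u(\om)\neq0$, so $\rho=\rho_*$. This gives six more points.
\end{proof}

\section{Metrics without symmetries}\label{S.asym}

The functions~\eqref{form} are affine in $(x_1,x_2)$. We first show that this leaves enough room to destroy all the symmetries of the sphere, and then prove Theorem~\ref{T2}.

\subsection{Deformations of the round metric}

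We keep the notation $z=x_1+ix_2$ and $\zeta=x_3+ix_4$ on a sphere~$\SS^m$, whose round metric we denote by~$h_0$.

\begin{lemma}\label{L.def}
Let $m\geq2$. There are smooth metrics $h$ on~$\SS^m$, arbitrarily close to~$h_0$ in the $C^\infty$ topology, that have trivial isometry group and satisfy
\begin{equation}\label{keep}
\De_hz=-mz\,.
\end{equation}
If $m\geq5$, we can also ensure that $\De_hu=\De_{h_0}u$ for every smooth function of the form
\begin{equation}\label{affine}
u=f_0(\zeta)+f_1(\zeta)\,x_1+f_2(\zeta)\,x_2\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal B$ be a small closed ball in the open dense set $\{z\neq0,\ x_{m+1}\neq0\}$, and let $\chi\not\equiv0$ be a smooth function supported in~$\mathcal B$ and small in the $C^\infty$ topology. We start by constructing a metric~$h$ which equals $h_0$ outside~$\mathcal B$ and has all the required properties except the one about isometries. In local coordinates we write $\sigma:=\sqrt{\det h}$ and $A:=\sigma h^{-1}$, so that $\De_hu=\sigma^{-1}\pd_i(A^{ij}\pd_ju)$. Let $\sigma_0$ and $A_0$ be the corresponding objects for~$h_0$.

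If $m\geq3$, we use the coordinates $(x_1,\dots,x_m)$ and set $h^{-1}:=(A_0+E)/\sigma_0$. Here
\begin{equation*}
E^{11}:=\pd_2^2\chi\,,\qquad E^{22}:=\pd_1^2\chi\,,\qquad E^{12}=E^{21}:=-\pd_1\pd_2\chi\,,
\end{equation*}
the entry $E^{mm}$ is determined by the condition $\det(A_0+E)=\det A_0$, and all other entries are zero. The determinant is an affine function of~$E^{mm}$ with positive slope, so $E^{mm}$ is smooth, small and supported in~$\mathcal B$. By construction $\sigma=\sigma_0$, and $\pd_1E^{1j}+\pd_2E^{2j}=0$ for $j=1,2$. Hence $\pd_i(E^{ij}\pd_ju)=0$ whenever $u$ is affine in $(x_1,x_2)$ with coefficients that depend only on $x_3,\dots,x_{m-1}$. This covers $x_1$ and~$x_2$, and also the functions~\eqref{affine} if $m\geq5$.

If $m=2$, we use the coordinates $(s,\vartheta)$ given by $z=se^{i\vartheta}$. A metric is the same thing as a positive density~$\sigma$ and a positive definite matrix~$A$ with determinant one. After dividing by~$e^{i\vartheta}$, the imaginary and real parts of~\eqref{keep} become
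\begin{gather}
\pd_s(s^2A^{s\vartheta})+\pd_\vartheta(s^2A^{\vartheta\vartheta})=0\,,\label{imag}\\
\pd_sA^{ss}+\pd_\vartheta A^{s\vartheta}-sA^{\vartheta\vartheta}=-2s\sigma\,.\label{real}
\end{gather}
The round metric satisfies them, with $A_0^{s\vartheta}=0$. We solve~\eqref{imag} by setting
\begin{equation*}
A^{s\vartheta}:=-\frac{\pd_\vartheta\chi}{s^2}\,,\qquad A^{\vartheta\vartheta}:=A_0^{\vartheta\vartheta}+\frac{\pd_s\chi}{s^2}\,,\qquad A^{ss}:=\frac{1+(A^{s\vartheta})^2}{A^{\vartheta\vartheta}}\,,
\end{equation*}
and we take~\eqref{real} as the definition of~$\sigma$, which is positive for small~$\chi$.

In both cases, the matrix $h^{-1}(dx_i,dx_j)$ with $i,j\in\{1,2\}$ differs somewhere from its round value $\delta_{ij}-x_ix_j$. For $m\geq3$ this is because $\pd_1^2\chi\not\equiv0$. For $m=2$ it is because $h\neq h_0$ and $(x_1,x_2)$ are coordinates on~$\mathcal B$.

We claim that, as a consequence, $h$ does not have constant curvature~$1$. Otherwise there would be an isometry $\Phi:(\SS^m,h)\to(\SS^m,h_0)$. On the connected set $\SS^m\setminus\mathcal B$ it agrees with an element of $O(m+1)$, so we can assume that it is the identity there. By~\eqref{keep}, $z\circ\Phi^{-1}$ is a complex spherical harmonic of degree one that equals~$z$ outside~$\mathcal B$. Hence $z\circ\Phi=z$. This gives $h^{-1}(dx_i,dx_j)=\delta_{ij}-x_ix_j$ for $i,j\in\{1,2\}$, a contradiction.

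Now choose a set $\mathcal P\subset\{z\neq0,\ x_{m+1}\neq0\}$ of $m+1$ linearly independent points whose mutual distances are all different. The only element of $O(m+1)$ that preserves~$\mathcal P$ is the identity. Carrying out the above construction in disjoint balls around these points, with smaller and smaller radii and functions~$\chi$, we obtain metrics $h_\nu\to h_0$ in~$C^\infty$ that satisfy~\eqref{keep} and the assertion about~\eqref{affine}. Let $K_\nu$ be the set of points where some sectional curvature of~$h_\nu$ is not~$1$. It is contained in the union of the balls and, by the claim, it meets each of them. Thus $K_\nu\to\mathcal P$ in the Hausdorff distance.

It remains to see that $h_\nu$ has trivial isometry group for large~$\nu$. We use Newman's theorem (see~\cite[Section III.9]{Bredon}): there is $c_0>0$ such that every effective action of a nontrivial compact Lie group on~$\SS^m$ has an orbit of round diameter at least~$c_0$. So, if the assertion failed along a subsequence, there would be isometries $\Phi_\nu$ of~$h_\nu$ that move some point a distance at least~$c_0$. By the Arzel\`a--Ascoli theorem, a further subsequence converges uniformly to an isometry~$\Phi$ of the round sphere other than the identity. Since $\Phi_\nu(K_\nu)=K_\nu$, we get $\Phi(\mathcal P)=\mathcal P$, which is impossible.
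\end{proof}

\subsection{Proof of Theorem~\ref{T2}}

The functions~\eqref{uodd} are of the form~\eqref{affine}, and their critical points do not depend on the metric. Part~(2) is therefore a direct consequence of Lemma~\ref{L.def}.

To prove part~(1), let $m:=d-1\geq2$ and let $\tau$ be the coordinate on $\SS^1=\RR/2\pi\mathbb Z$. We consider the metric
\begin{equation*}
g:=d\tau^2+y(\tau)^{4/m}\,h\,,
\end{equation*}
where $h$ is given by Lemma~\ref{L.def} and $y$ is a positive function to be chosen. By~\eqref{keep}, for any complex function $\varphi(\tau)$ we have
\begin{equation}\label{sep}
\De_g\Big(\frac\varphi y\,z\Big)=\frac{\varphi''-Q_y\varphi}y\,z\,,\qquad Q_y:=\frac{y''}y+m\,y^{-4/m}\,.
\end{equation}
We need periodic solutions of $-\varphi''+Q_y\varphi=\la\varphi$ that do not vanish, and these will come from double eigenvalues.

Recall that a smooth real potential~$Q$ on~$\SS^1$ is called a finite-gap potential when only finitely many spectral gaps of $-\pd_\tau^2+Q$ on the line are open. In this case, all but finitely many eigenvalues of this operator on~$\SS^1$ are double. We will use the fact that finite-gap potentials are dense in the real Sobolev space $H^1(\SS^1)$; see~\cite{MO} or~\cite{KP}.

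\begin{lemma}\label{L.warp}
There are smooth functions~$y$, arbitrarily close to~$1$ in $C^2(\SS^1)$, such that $Q_y$ is a finite-gap potential and $y$ has exactly two critical points, which are nondegenerate and not antipodal.
\end{lemma}

\begin{proof}
For small $\eta>0$, the function $y_0:=1+\eta(\cos\tau+\frac1{10}\sin2\tau)$ satisfies the condition on the critical points, and this condition is open in~$C^2$. The map $y\mapsto Q_y$ is smooth from a neighborhood of~$y_0$ in $H^3(\SS^1)\subset C^2(\SS^1)$ to $H^1(\SS^1)$. Its derivative at~$y_0$ is
\begin{equation*}
f\mapsto\frac1{y_0}\Big[f''-\Big(\frac{y_0''}{y_0}+4y_0^{-4/m}\Big)f\Big]\,.
\end{equation*}
The coefficient in parentheses is positive for small~$\eta$, so this is an isomorphism. By the inverse function theorem and the density of finite-gap potentials, there are functions~$y$ arbitrarily close to~$y_0$ in~$H^3$ for which $Q_y$ is finite-gap. They are smooth because they solve the ODE $y''=Q_yy-my^{1-4/m}$.
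\end{proof}

\begin{lemma}\label{L.wkb}
Let $Q$ be a smooth real potential on~$\SS^1$. For large~$\la$, there are complex solutions $\varphi_\la$ of $-\varphi''+Q\varphi=\la\varphi$ such that $|\varphi_\la|\to1$ in $C^2([0,2\pi])$ as $\la\to\infty$.
\end{lemma}

\begin{proof}
Put $\mu:=\sqrt\la$, $p:=\sqrt{\la-Q}$ and
\begin{equation*}
\phi(\tau):=\Big(\frac\mu{p(\tau)}\Big)^{1/2}\exp\Big(i\int_0^\tau p\Big)\,.
\end{equation*}
Then $\phi^{(j)}=\cO(\mu^j)$ for $j\leq2$, and $\phi''+p^2\phi=p^{1/2}(p^{-1/2})''\phi=\cO(\mu^{-2})$. Let $\varphi_\la$ be the exact solution with the same Cauchy data as~$\phi$ at $\tau=0$, and let $f:=\varphi_\la-\phi$. The energy $\mathcal E:=|f'|^2+p^2|f|^2$ vanishes at~$0$ and satisfies
\begin{equation*}
|\mathcal E'|\leq C\mu^{-2}(\mathcal E^{1/2}+\mathcal E)\,,
\end{equation*}
so $\mathcal E=\cO(\mu^{-4})$ on $[0,2\pi]$. Using the equation for~$f''$, we obtain $f^{(j)}=\cO(\mu^{j-3})$ for $j\leq2$. Therefore
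\begin{equation*}
|\varphi_\la|^2=\frac\mu p+2\Real(\overline\phi f)+|f|^2=1+\cO(\mu^{-1})
\end{equation*}
in the $C^2$ norm.
\end{proof}

Take $y$ as in Lemma~\ref{L.warp}, and let $\la$ run over the double eigenvalues of $-\pd_\tau^2+Q_y$ on~$\SS^1$, which tend to infinity. For these values every solution of the ODE is periodic, and in particular so is the solution $\varphi_\la$ of Lemma~\ref{L.wkb}. By~\eqref{sep},
\begin{equation*}
u_\la:=\Real\Big(\frac{\varphi_\la(\tau)}{y(\tau)}\,z\Big)
\end{equation*}
is an eigenfunction of~$g$ with eigenvalue~$\la$. For large~$\la$ we can apply Lemma~\ref{L.red} with $X=\SS^1$, $\Psi=\varphi_\la/y$ and $B=0$. The functions $U_\pm=\pm|\varphi_\la|/y$ converge to $\pm1/y$ in $C^2(\SS^1)$, so each of them eventually has exactly two critical points, both nondegenerate. Hence $u_\la$ is a Morse function with four critical points.

To finish, let us check that $g$ has no nontrivial isometries if $y$ and~$h$ are close enough to~$1$ and~$h_0$ in~$C^2$. Write $w:=y^{2/m}$. For vectors $V,V'$ tangent to~$\SS^m$, the Ricci tensor of the warped product is given by
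\begin{gather*}
\Ric(\pd_\tau,\pd_\tau)=-m\frac{w''}w\,,\qquad \Ric(\pd_\tau,V)=0\,,\\
\Ric(V,V')=\Ric_h(V,V')-\Big(\frac{w''}w+(m-1)\frac{w'^2}{w^2}\Big)g(V,V')\,.
\end{gather*}
Thus $\pd_\tau$ is an eigenvector with eigenvalue close to~$0$, while all the other eigenvalues are close to $m-1\geq1$. Any isometry must then send $\pd_\tau$ to $\pm\pd_\tau$ and permute the slices $\{\tau\}\times\SS^m$. It is therefore of the form $(\tau,\om)\mapsto(\kappa(\tau),\Phi(\om))$, with $\kappa$ an isometry of the circle.

The volume of a slice is proportional to $y(\tau)^2$, so $y\circ\kappa=y$. Hence $\kappa$ fixes the maximum and the minimum of~$y$, and since these are not antipodal, $\kappa$ is the identity. Then $\Phi$ is an isometry of~$h$, so it is the identity as well. The theorem follows.

\section*{Appendix A. A value of a hypergeometric polynomial}

Here we prove that $b_1(r_*)\neq0$ when $n$ is a prime larger than $d\geq3$. Some hypothesis is needed, since $b_1(r_*)=0$ for $n=d=3$.

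Let $j:=(n-1)/2\geq2$. By the reflection symmetry of the Jacobi polynomials~\cite[Table 18.6.1]{DLMF}, $b_1(r)$ is a nonzero multiple of
\begin{equation*}
r\,F\Big(-j,\frac{n+d}2;\frac{d-1}2;1-r^2\Big)\,.
\end{equation*}
As $1-r_*^2=1/n$, we must show that $T_0+\dots+T_j\neq0$, where $T_0:=1$ and
\begin{equation*}
\frac{T_{i+1}}{T_i}=-\frac{j-i}{i+1}\cdot\frac{n+d+2i}{n\,(d-1+2i)}\,,\qquad 0\leq i\leq j-1\,.
\end{equation*}

Let $v_n$ denote the $n$-adic valuation. The integers $j-i$ and $i+1$ are not divisible by~$n$. Moreover, $n<n+d+2i<3n$, so $n+d+2i$ is divisible by~$n$ only when $d+2i=n$. It follows that $v_n(T_{i+1})<v_n(T_i)$, except when $d+2i=n$, in which case the two valuations are equal.

If $d>3$, the exception does not occur for $i=j-1$. Then $T_j$ has smaller valuation than all the other terms, and the sum is not zero. If $d=3$, the exception occurs precisely for $i=j-1$, and $T_j=-T_{j-1}/j^2$. Thus
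\begin{equation*}
T_{j-1}+T_j=\frac{(j-1)(j+1)}{j^2}\,T_{j-1}
\end{equation*}
has the same valuation as~$T_{j-1}$, which is smaller than that of all the preceding terms. Again the sum is not zero.

\begin{thebibliography}{99}

\bibitem{Bredon} G.E. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, New York, 1972.

\bibitem{BLS} L. Buhovsky, A. Logunov, M. Sodin, Eigenfunctions with infinitely many isolated critical points, Int. Math. Res. Not. 2020, 10100--10113.

\bibitem{EGP} A. Enciso, A. Garc\'\i a-Ruiz, D. Peralta-Salas, Inverse localization and global approximation for some Schr\"odinger operators on hyperbolic spaces, arXiv preprint, 2022.

\bibitem{EP} A. Enciso, D. Peralta-Salas, Eigenfunctions with prescribed nodal sets, J. Differential Geom. 101 (2015) 197--211.

\bibitem{GY} P. Gu, S.-T. Yau, Many critical points for eigenfunctions on closed surfaces, arXiv:2612.03571.

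\bibitem{JN} D. Jakobson, N. Nadirashvili, Eigenfunctions with few critical points, J. Differential Geom. 53 (1999) 177--182.

\bibitem{JZ} J. Jung, S. Zelditch, Boundedness of the number of nodal domains for eigenfunctions of generic Kaluza--Klein 3-folds, Ann. Inst. Fourier 70 (2020) 971--1027.

\bibitem{KP} T. Kappeler, J. P\"oschel, \emph{KdV \& KAM}, Springer, Berlin, 2003.

\bibitem{Koz} K. Kozhasov, On fully real eigenconfigurations of tensors, SIAM J. Appl. Algebra Geom. 2 (2018) 339--347.

\bibitem{Lewy} H. Lewy, On the minimum number of domains in which the nodal lines of spherical harmonics divide the sphere, Comm. Partial Differential Equations 2 (1977) 1233--1244.

\bibitem{MO} V.A. Marchenko, I.V. Ostrovskii, Approximation of periodic by finite-zone potentials, Selecta Math. Soviet. 6 (1987) 101--136.

\bibitem{DLMF} F.W.J. Olver, D.W. Lozier, R.F. Boisvert, C.W. Clark (eds.), \emph{NIST handbook of mathematical functions}, Cambridge University Press, Cambridge, 2010.

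\bibitem{Yau} S.-T. Yau, Problem section, in: \emph{Seminar on Differential Geometry}, Ann. of Math. Stud. 102, Princeton University Press, Princeton, 1982, 669--706.

\end{thebibliography}

\end{document}
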